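# Two-sided moment estimates for chaoses without regular moment growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give two-sided estimates for all moments $p\ge2$ of decoupled chaoses of any order, assuming only that one moment of order greater than $2$ is uniformly bounded. Meller's theorem assumes $\|X\|_{2p}\le K\|X\|_p$ for every $p$. For identically distributed centered variables, our result covers every law with finite variance. The constant in the lower bound does not depend on the laws. For kurtosis at most $K$, the constant in the upper bound is of order $(\log K/\log\log K)^d$, and this is optimal. We also obtain two-sided tail estimates, and two-sided moment estimates for arbitrary polynomials in independent, possibly nonsymmetric, variables.

## 1. Introduction and results

Let
$$S=\sum_{i_1,\dots,i_d\le n}a_{i_1\dots i_d}X^1_{i_1}\cdots X^d_{i_d},$$
where the $X_i^j$ are independent and symmetric. We seek a deterministic expression comparable to $\|S\|_p$, with constants independent of $n$, $p$ and the coefficients.

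### 1.1 Previous results

Latała solved the problem for all laws when $d=1$ [L97], and for Gaussian variables in every order [L06]. Adamczak and Wolff [AW] extended the Gaussian result to general polynomials. Adamczak and Latała [AL] treated log-concave tails for $d\le3$ and exponential variables for all $d$. Kolesko and Latała [KL] treated log-convex tails for all $d$.

Under *regular moment growth*,
$$\|X_i^j\|_{2p}\le K\|X_i^j\|_p\qquad\text{for all }p\ge1,\tag{R}$$
Meller proved the Adamczak–Latała formula for $d=2$ [M19] and recently for all $d$ [M26, Theorem 1.2]. Zhao [Z] then transferred it to Banach-space coefficients, again under regular moment growth.

For other laws and $d\ge2$, the general results I know are one-sided or have constants depending on $p$; see [GLZ, BS, DW, DHWZ].

Here we replace (R) by a single moment bound and impose no shape condition on the tails. This appears to be new already for $d=2$.

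### 1.2 Notation

To include general polynomials, we allow each variable to be a vector of bounded dimension. For $j\in[d]$ and $i\in[n]$, let $X_i^j$ be independent symmetric random vectors in Euclidean spaces $V_i^j$ of dimension at most $r$. We assume they are *isotropic*: $\mathbb E\langle b,X_i^j\rangle^2=|b|^2$. The *scalar case* is $V_i^j=\mathbb R$, with variance one.

Put
$$E_j=\bigoplus_iV_i^j,\qquad X^j=(X_i^j)_i\in E_j,\qquad E_I=\bigotimes_{j\in I}E_j,\qquad X^I=\bigotimes_{j\in I}X^j,$$
with $E_\varnothing=\mathbb R$. All Euclidean norms are written $|\cdot|$. For $A\in E_{[d]}$, the chaos is $S=\langle A,X^{[d]}\rangle$.

If $A\in E_J$, $I\subseteq J$ and $x\in E_I$, then $A[x]\in E_{J\setminus I}$ denotes the contraction. For $s\in I$, the *rows* $x_{s,i}$ of $x\in E_I$ are its components in the decomposition $E_I=\bigoplus_iV_i^s\otimes E_{I\setminus\{s\}}$.

Define the tail exponents
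$$N_i^j(z)=\sup_b\Big(-\log\mathbb P\big(|\langle b,X_i^j\rangle|\ge|\langle b,z\rangle|\big)\Big),\qquad
\widehat N_i^j(z)=\begin{cases}|z|^2,&|z|\le1,\\ \max(1,N_i^j(z)),&|z|>1.\end{cases}$$
In the scalar case $N_i^j(z)=-\log\mathbb P(|X_i^j|\ge|z|)$. For $p\ge2$ set
$$R_{I,s}(p)=\{x\in E_I:\ |x|^2\le p,\ \max_i|x_{s,i}|\le1\},$$
$$B_{\{j\}}(p)=\Big\{z\in E_j:\sum_i\widehat N_i^j(z_i)\le p\Big\},\qquad B_I(p)=\bigcup_{s\in I}R_{I,s}(p)\quad(|I|\ge2).$$
Thus only singleton blocks depend on the laws, and $R_{I,s}(p)\subseteq B_I(p)$ for every $I$. For $A\in E_J$ let
$$\|A\|_{(p)}=\max_{\mathcal J\text{ a partition of }J}\ \sup\Big\{\Big|\Big\langle A,\bigotimes_{I\in\mathcal J}x^I\Big\rangle\Big|:\ x^I\in B_I(p)\Big\}.$$
For $J=\varnothing$ this is $|A|$. Directly from the definition,
$$|A|\le\|A\|_{(p)},\qquad \|A[x]\|_{(p)}\le\|A\|_{(p)}\quad\text{for }x\in B_I(p).\tag{1}$$

Our moment functional is
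$$\Phi_p(A)=\Bigg(\sum_{I\subseteq[d]}\ \sum_{\mathbf i\in[n]^I}\mathbb E\,\Big\|A\Big[\bigotimes_{j\in I}X^j_{i_j}\Big]\Big\|_{(p)}^p\Bigg)^{1/p}.$$
In the scalar case, let $A_{\mathbf i}$ be the slice obtained by fixing the indices in $I$. Then
$$\Phi_p(A)^p=\sum_{I\subseteq[d]}\ \sum_{\mathbf i\in[n]^I}\|A_{\mathbf i}\|_{(p)}^p\prod_{j\in I}\|X^j_{i_j}\|_p^p .$$
The term $I=\varnothing$ is $\|A\|_{(p)}^p$. Sums over slices of this kind also appear in [GLZ, KL].

### 1.3 Results

Our only hypothesis is that, for some $\beta\ge1$,
$$\|\langle b,X_i^j\rangle\|_{2+1/\beta}\le\beta|b|\qquad\text{for all }i,j,b.\tag{H$_\beta$}$$
A bound $\|\langle b,X_i^j\rangle\|_{2+\epsilon}\le M|b|$ gives (H$_\beta$) with $\beta=\max(M,1/\epsilon)$. Unless stated otherwise, $c,C>0$ depend only on $d$ and $r$.

**Theorem 1 (moments).** Under (H$_\beta$), for every $A$ and every $p\ge2$,
$$c\,\Phi_p(A)\le\|S\|_p\le C\beta^d\,\Phi_p(A),$$
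where infinite values are allowed. The lower bound holds without (H$_\beta$). The factor $\beta^d$ is optimal up to a constant depending on $d$, already for i.i.d. scalar variables.

**Theorem 2 (tails).** Under (H$_\beta$), for every $A$ and every $p\ge2$,
$$\mathbb P\big(|S|>C\beta^d\|A\|_{(p)}\big)\le2e^{-p/(12\beta)},\qquad
\mathbb P\big(|S|\ge c_\beta\|A\|_{(p)}\big)\ge e^{-C_\beta p},$$
where $c_\beta,C_\beta>0$ depend only on $d,r,\beta$.

We record four comments on the scalar case.

* **Every law is covered.** Let the variables be i.i.d. with variance one. If some moment of order greater than $2$ is finite, Theorem 1 applies. Otherwise, for $A\ne0$, both $\Phi_p(A)$ and $\|S\|_p$ are infinite when $p>2$, while $\|S\|_2=|A|\le\Phi_2(A)$. So $\|S\|_p\asymp\Phi_p(A)$ always holds, with constants depending only on $d$ and the law. Centered nonsymmetric variables reduce to symmetric ones by symmetrization, at a cost of $2^d$.
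* **Bounded kurtosis.** If $\mathbb EX^4\le K$, Hölder's inequality gives $\|X\|_{2+1/\beta}\le K^{1/(4\beta)}$. So (H$_\beta$) holds once $4\beta\log\beta\ge\log K$. For large $K$, the upper constant is therefore $C(\log K/\log\log K)^d$. Section 6.1 shows that this is optimal too.
* **The slice terms are needed.** For $d=n=1$ and $A=1$, Markov's inequality gives $\|A\|_{(2p)}\le e^2\|X\|_p$. A formula using only $\|A\|_{(p)}$ would thus force $\|X\|_{2p}\lesssim\|X\|_p$ for all $p\ge2$.
* **Hilbert-space coefficients.** These are included by adding a standard Gaussian family $g$, since $\|\langle g,S\rangle\|_p=\|g_1\|_p\,\||S|\|_p$.

**Corollary 3.** In the scalar case, $\|A\|_{(p)}$ is comparable to the sum of Adamczak–Latała partition norms used in [M26], for all laws and with constants depending only on $d$. Under (R), $\Phi_p(A)\le C_{d,K}\|A\|_{(p)}$. Hence Theorem 1 contains [M26, Theorem 1.2].

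For general polynomials, let $Z_1,\dots,Z_n$ be independent real variables with finite moments of order $2D$. No symmetry is assumed. Let $P_i$ be a random vector whose coordinates form an orthonormal basis of
$$\mathcal V_i=\operatorname{span}\{Z_i^k-\mathbb EZ_i^k:1\le k\le D\}\subset L_2,$$
and put $P=(P_i)_i$. Every polynomial $f$ of degree at most $D$ has an orthogonal expansion
$$f(Z)=\mathbb Ef(Z)+\sum_{k=1}^D\langle A_k,P^{\otimes k}\rangle .$$
Here $A_k$ is symmetric and vanishes on the blocks in which two of $i_1,\dots,i_k$ coincide. Define $\Phi_p$ using independent copies $X_i^j$ of $P_i$ multiplied by independent random signs.

**Corollary 4 (all polynomials).** Suppose that $\|g\|_{2+1/\beta}\le\beta\|g\|_2$ for all $i$ and all $g\in\mathcal V_i$. Then, for $p\ge2$,
$$c_D\sum_{k=1}^D\Phi_p(A_k)\le\|f(Z)-\mathbb Ef(Z)\|_p\le C_D\beta^D\sum_{k=1}^D\Phi_p(A_k).$$
For i.i.d. variables with $\mathbb E|Z_1|^{2D+\epsilon}<\infty$, the hypothesis holds with $\beta$ depending only on $D$ and the law.

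We do not treat general Banach spaces. For log-convex tails, the constants of [KL] are independent of the law. By the optimality statement in Theorem 1, such uniformity over all laws is impossible for $\Phi_p$.

### 1.4 Method

Following Aden-Ali [AA] and Meller [M26], we perturb the parameters $x^I$ randomly and apply the entropy inequality. The identification of the resulting variance terms with merged blocks is Meller's. Two changes remove the need for regularity.

First, we perturb by Student variables in place of Gaussian ones. A large shift $z$ then costs entropy of order $\log|z|$, which Chebyshev's inequality bounds by $N(z)$ for every law. Such priors were used in sparse regression by Dalalyan and Tsybakov [DT].

Second, we clip each summand at a level determined by the rarity of the observed value. Bounded influence functions in entropy arguments go back to Catoni and Giulini [CG].

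We use no earlier two-sided estimate for chaoses of order at least two.

## 2. Four lemmas

Fix orthonormal bases of the $V_i^j$, and use the induced bases of the $E_I$. Let $\varepsilon^j\in E_j$ have independent random signs as coordinates, independent of everything else. Write $\varepsilon^I=\bigotimes_{j\in I}\varepsilon^j$.

**Lemma 5.** Let $2<q\le4$. Let $\xi^1,\dots,\xi^k$ be independent isotropic vectors with $\|\langle w,\xi^l\rangle\|_q\le M|w|$ for all $w$. Then $T=\langle b,\xi^1\otimes\dots\otimes\xi^k\rangle$ satisfies
$$\|T\|_2=|b|,\qquad\|T\|_q\le M^k|b|,\qquad\mathbb E|T|\ge c(M,k,q)|b|.$$
A vector with independent symmetric components, each satisfying the hypothesis with constant $M_0$, satisfies it with $M=2M_0$.

*Proof.* Isotropy gives the first identity. Write $T=\langle W,\xi^k\rangle$, with $W$ independent of $\xi^k$. By Minkowski's inequality,
$$\|T\|_q\le M\||W|\|_q\le M\Big(\sum_\alpha\|W_\alpha\|_q^2\Big)^{1/2}.$$
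Induction gives the second claim, and Hölder's inequality gives the third. The last statement follows from the Khintchine and Minkowski inequalities. ∎

**Lemma 6.** Let $X=X_i^j$ and $N=N_i^j$. Then $N$ is even and lower semicontinuous, and
$$|z|^2\le e^{N(z)},\qquad\mathbb P\big(N(X/r)>t\big)\le4re^{-t}\quad(t\ge0).$$

*Proof.* The function $N$ is a supremum of even lower semicontinuous functions. The first inequality is Chebyshev's inequality with $b=z$.

For the second, take $m=\lfloor e^t/2\rfloor+1$ independent copies $X_1,\dots,X_m$ of $X$. Call $k$ *exceptional* if
$$X_k/r\notin\operatorname{conv}\{0,\pm X_l:l\ne k\}.$$
Among the $X_l$, choose a basis of their span with maximal volume. By Cramer's rule, every $X_k$ has coefficients in $[-1,1]$ in this basis. So at most $r$ indices are exceptional. By exchangeability, $m$ is exceptional with probability at most $r/m\le2re^{-t}$.

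If $N(z/r)>t$, some $b$ satisfies $\mathbb P(|\langle b,X\rangle|\ge|\langle b,z\rangle|/r)<e^{-t}$. Given $X_m=z$, the index $m$ is then exceptional with probability at least $1-(m-1)e^{-t}\ge1/2$. The claim follows. ∎

In particular, the sets $B_I(p)$ are bounded and $\|\cdot\|_{(p)}$ is a norm.

Let $\xi^I\in E_I$ have independent coordinates with density proportional to $(3+u^2)^{-3}$. These coordinates have variance $1$ and fourth moment $9$. Write $\mathrm{KL}$ for relative entropy.

**Lemma 7.** If $x\in B_I(p)$, then $\mathrm{KL}\big(\mathrm{Law}(x+\xi^I)\,\|\,\mathrm{Law}(\xi^I)\big)\le3rp$.

*Proof.* By symmetry of $\xi$ and concavity of the logarithm, shifting one coordinate by $u$ costs
$$3\,\mathbb E\log\frac{3+(\xi+u)^2}{3+\xi^2}\le3\,\mathbb E\log\frac{3+\xi^2+u^2}{3+\xi^2}\le3\log(1+u^2/3)\le u^2 .$$
Relative entropy is additive over coordinates, so $x\in R_{I,s}(p)$ costs at most $p$.

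Now let $x\in B_{\{j\}}(p)$. A row with $|x_i|\le1$ costs at most $|x_i|^2=\widehat N_i^j(x_i)$. For any other row, put $t=\widehat N_i^j(x_i)\ge1$. By Lemma 6, it costs at most $3r\log(1+e^t/3)\le3rt$. Sum over the rows. ∎

Let $[\tau]_L=\max(-L,\min(\tau,L))$.

**Lemma 8.** Suppose that $\|\tau\|_4\le M\|\tau\|_2<\infty$, with $M\ge1$, and put $a=1/(2M^4)$. For every $L>0$,
$$a\,\mathbb E\tau\le\mathbb E\Big(a[\tau]_L+\frac{[\tau]_L^2}{L}\Big)+\|\tau\|_2\,\mathbf 1_{\{\|\tau\|_2>L\}}.$$

*Proof.* Put $\sigma=\|\tau\|_2$. If $\sigma>L$, use $\mathbb E|\tau-[\tau]_L|\le\sigma$.

Suppose $\sigma\le L$. We have $\mathbb E|\tau-[\tau]_L|=\mathbb E(|\tau|-L)_+\le\sigma^2/(4L)$. The Paley–Zygmund inequality gives $\mathbb P(|\tau|\ge\sigma/2)\ge a$, so $\mathbb E[\tau]_L^2/L\ge a\sigma^2/(4L)$. Combining these two bounds proves the claim. ∎

## 3. The main estimate

Fix $p\ge2$ and put $\kappa_i^j=\max(1,\widehat N_i^j)$. For $\gamma\ge1$, call a random vector $Y=(Y_i)_i\in E_j$ *$\gamma$-tame* if its components are independent and symmetric and
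$$\kappa_i^j(Y_i)\le p\ \text{ a.s.},\qquad\mathbb E\Big[\Big(1+\frac{|Y_i|^2}{\gamma^2}\Big)e^{\kappa_i^j(Y_i)/\gamma}\Big]\le6r.\tag{2}$$
For example, $\varepsilon^j/r$ is $1$-tame. Hypothesis (H$_\beta$) is not used in this section.

**Proposition 9.** Let $J\subseteq[d]$, and let $Y^j$, $j\in J$, be independent and $\gamma_j$-tame. For every $A\in E_J$,
$$\Big\|\Big\langle A,\bigotimes_{j\in J}Y^j\Big\rangle\Big\|_p\le C\,\|A\|_{(p)}\prod_{j\in J}\gamma_j .$$

*Proof.* We use induction on $|J|$. The case $J=\varnothing$ is trivial. Fix $m\in J$ and write $J'=J\setminus\{m\}$, $Y=Y^m$, $\gamma=\gamma_m$ and $\kappa_\ell=\kappa^m_\ell$. Normalize $\|A\|_{(p)}=1$.

Apply the induction hypothesis conditionally on $Y$. It remains to bound the $L_p$ norm of $\|A[Y]\|_{(p)}$ by $C\gamma$.

Fix a partition $\mathcal J$ of $J'$. Call $x=(x^I)_{I\in\mathcal J}$ *admissible* if $x^I\in B_I(p)$ for all $I$, and put
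$$h(x)=A\Big[\bigotimes_{I\in\mathcal J}x^I\Big]=(h_\ell(x))_{\ell\le n}\in E_m .$$
The vector $Y$ is symmetric, and the number of partitions depends only on $d$. It therefore suffices to prove
$$\Big\|\Big(\sup_{x\text{ admissible}}\langle h(x),Y\rangle\Big)_+\Big\|_p\le C\gamma.\tag{3}$$

**Step 1: a deterministic inequality.** Let $U\subseteq J'$ and $H\in E_{U\cup\{m\}}$. We claim that, for $F\subseteq[n]$ and $y_\ell\in V_\ell^m$,
$$\sum_{\ell\in F}\kappa_\ell(y_\ell)\le p\quad\Longrightarrow\quad\sum_{\ell\in F}|H[y_\ell]|\le C\|H\|_{(p)}.\tag{4}$$
Indeed, $|F|\le p$, and $y^\eta=\sum_{\ell\in F}\eta_\ell y_\ell$ belongs to $B_{\{m\}}(p)$ for every $\eta\in\{\pm1\}^F$. By Lemma 5,
$$\sum_{\ell\in F}|H[y_\ell]|\le C\,\mathbb E\sum_{\ell\in F}|\langle H[y_\ell],\varepsilon^U\rangle|
=C\,\mathbb E\max_\eta\langle H[y^\eta],\varepsilon^U\rangle
\le C\,2^{|F|/p}\max_\eta\|\langle H[y^\eta],\varepsilon^U\rangle\|_p .$$
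The induction hypothesis for the vectors $\varepsilon^j/r$, together with (1), gives (4).

**Step 2: smoothing.** For admissible $x$, let $\theta=(x^I+\xi^I)_{I\in\mathcal J}$, with independent $\xi^I$ as in Lemma 7. Denote its law by $\rho_x$ and the corresponding expectation by $\mathbb E_x$. Then
$$\mathbb E_xh(\theta)=h(x),\qquad\mathrm{KL}(\rho_x\|\rho_0)\le3rdp.$$

For $\mathcal R\subseteq\mathcal J$, put $A_{\mathcal R}=A[\bigotimes_{I\in\mathcal J\setminus\mathcal R}x^I]$. By (1), $\|A_{\mathcal R}\|_{(p)}\le1$. For $y\in V^m_\ell$ we have the orthogonal expansion
$$\langle h_\ell(\theta),y\rangle=\sum_{\mathcal R\subseteq\mathcal J}\Big\langle A_{\mathcal R}[y],\bigotimes_{I\in\mathcal R}\xi^I\Big\rangle .$$
This is a linear form in the tensor product of the isotropic vectors $(1,\xi^I)$. By Lemma 5, its $L_4$ norm is at most $M=4^d$ times its $L_2$ norm. Moreover,
$$\sigma_\ell(y)^2:=\mathbb E_x\langle h_\ell(\theta),y\rangle^2=\sum_{\mathcal R}|A_{\mathcal R}[y]|^2,\qquad
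v_\ell^2:=\mathbb E_x|h_\ell(\theta)|^2=\sum_{\mathcal R}|(A_{\mathcal R})_{m,\ell}|^2 .$$
There is a constant $C_1=C_1(d,r)$ such that, for every admissible $x$,
$$\sum_{\ell\in F}\sigma_\ell(y_\ell)\le C_1\quad\text{if }\sum_{\ell\in F}\kappa_\ell(y_\ell)\le p,\tag{5}$$
$$\sum_\ell u_\ell v_\ell\le C_1\quad\text{if }0\le u_\ell\le1\text{ and }\sum_\ell u_\ell^2\le p.\tag{6}$$
For (5), apply (4) to each $A_{\mathcal R}$ and sum. For (6), test $A_{\mathcal R}$ against the tensor whose $\ell$th row has length $u_\ell$ and points in the direction of $(A_{\mathcal R})_{m,\ell}$. This tensor lies in $R_{U\cup\{m\},m}(p)$, where $U=\bigcup\mathcal R$. Then sum over $\mathcal R$.

**Step 3: clipping.** With $a=1/(2M^4)$, define
$$\lambda=\frac p{8C_1\gamma},\qquad L_\ell(y)=1+\frac{\kappa_\ell(y)}{4\gamma},$$
$$w_\ell(y,\theta)=\big[\lambda\langle h_\ell(\theta),y\rangle\big]_{L_\ell(y)},\qquad
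\varphi_\ell(y,\theta)=a\,w_\ell(y,\theta)+\frac{w_\ell(y,\theta)^2}{L_\ell(y)} .$$
As functions of $(y,\theta)$, these do not depend on $x$.

Fix an admissible $x$ and a vector $y=(y_\ell)$ with $\kappa_\ell(y_\ell)\le p$ for all $\ell$. Let
$$G=\{\ell:\lambda\sigma_\ell(y_\ell)>L_\ell(y_\ell)\}.$$
We claim that $\sum_{\ell\in G}\kappa_\ell(y_\ell)\le p$. Otherwise some $F\subseteq G$ satisfies $p/2\le\sum_{\ell\in F}\kappa_\ell(y_\ell)\le p$: take a single term of size at least $p/2$ if there is one, and otherwise add terms one at a time. Then (5) gives the contradiction
$$\frac p{8\gamma}\le\sum_{\ell\in F}\frac{\kappa_\ell(y_\ell)}{4\gamma}<\lambda\sum_{\ell\in F}\sigma_\ell(y_\ell)\le\frac p{8\gamma}.$$
Hence (5) applies to $G$, and $\lambda\sum_{\ell\in G}\sigma_\ell(y_\ell)\le p$. Applying Lemma 8 for each $\ell$ and summing, we get
$$a\lambda\langle h(x),y\rangle\le p+\mathbb E_x\sum_\ell\varphi_\ell(y_\ell,\theta).\tag{7}$$

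**Step 4: exponential moments.** For fixed $\theta$, let $\psi_\ell(\theta)=\log\mathbb E e^{\varphi_\ell(Y_\ell,\theta)}$. Since $|\varphi_\ell|\le2|w_\ell|\le2L_\ell$ and $L_\ell\ge1$, Taylor's formula gives
$$e^{\varphi_\ell}\le1+aw_\ell+3w_\ell^2e^{2L_\ell}.$$
The function $w_\ell$ is odd in $y$, so $\mathbb Ew_\ell(Y_\ell,\theta)=0$. Also
$$w_\ell^2\le\min\big(1,\lambda^2\gamma^2|h_\ell(\theta)|^2\big)\Big(\frac{|y|^2}{\gamma^2}+L_\ell^2\Big),\qquad
\Big(\frac{|y|^2}{\gamma^2}+L_\ell^2\Big)e^{2L_\ell}\le e^4\Big(1+\frac{|y|^2}{\gamma^2}\Big)e^{\kappa_\ell(y)/\gamma}.$$
By (2), $\psi_\ell(\theta)\le C\min(1,\lambda^2\gamma^2|h_\ell(\theta)|^2)$. Therefore $\mathbb E_x\psi_\ell\le Cu_\ell^2$, where $u_\ell=\min(1,\lambda\gamma v_\ell)$.

If $|u|^2>p$, then (6) applied to $\sqrt p\,u/|u|$ gives
$$p<\sqrt p\,|u|\le\lambda\gamma\sum_\ell\frac{\sqrt p\,u_\ell}{|u|}v_\ell\le\lambda\gamma C_1=\frac p8,$$
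which is impossible. Thus, for every admissible $x$,
$$\mathbb E_x\sum_\ell\psi_\ell(\theta)\le Cp.\tag{8}$$

**Step 5: the entropy inequality.** Put
$$\Lambda(y)=\int\exp\Big(\sum_\ell\big(\varphi_\ell(y_\ell,\theta)-\psi_\ell(\theta)\big)\Big)\,d\rho_0(\theta).$$
The exponent is bounded, because $L_\ell\le1+p$. Independence gives $\mathbb E\Lambda(Y)=1$.

Apply the inequality $\int f\,d\rho_x\le\mathrm{KL}(\rho_x\|\rho_0)+\log\int e^f\,d\rho_0$ to this exponent. Together with (7) and (8), it gives, almost surely and simultaneously for all admissible $x$,
$$a\lambda\langle h(x),Y\rangle\le Cp+\log\Lambda(Y).$$
Since $\mathbb P(\log\Lambda(Y)>t)\le e^{-t}$, we have $\|(\log\Lambda(Y))_+\|_p\le p$. Dividing by $a\lambda$ proves (3). ∎

## 4. Upper bounds

Assume (H$_\beta$), and set
$$\gamma=12\beta,\qquad\widetilde X_i^j=X_i^j\,\mathbf 1_{\{N_i^j(X_i^j/r)\le p\}}.$$
Both $\widetilde X_i^j$ and $X_i^j-\widetilde X_i^j$ are symmetric.

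**Lemma 10.** The vector $\widetilde X^j/r$ is $\gamma$-tame, and $\mathbb E|X_i^j-\widetilde X_i^j|^2\le3r^2\beta e^{-p/\gamma}$.

*Proof.* Drop the indices and let $Q=\max(1,N(X/r))$. Lemma 6 gives $\mathbb P(Q>t)\le4re^{-t}$ for $t\ge0$. Hence $\mathbb Ee^{Q/2}\le5r$.

Let $q=2+1/\beta$. Then $\||X|\|_q^2\le r\beta^2$, and the exponent conjugate to $q/2$ is $2\beta+1\le3\beta$. By Hölder's inequality,
$$\mathbb E|X|^2e^{2Q/\gamma}\le r\beta^2\big(\mathbb Ee^{Q/2}\big)^{1/(3\beta)}\le5r^2\beta^2 .$$
Since $\mathbb E|X|^2\le r$, the Cauchy–Schwarz inequality gives $\mathbb E|X|^2e^{Q/\gamma}\le3r^2\beta$. This proves the second claim.

Finally, $\kappa(\widetilde X/r)\le\min(Q,p)$, and the expectation in (2) is at most $5r+3\beta/\gamma^2\le6r$. ∎

For the discarded part we use a Rosenthal inequality with a free parameter, of the type found by Pinelis [P]. For independent symmetric real variables $\zeta_i$, $p\ge2$ and $g\ge1$,
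$$\Big\|\sum_i\zeta_i\Big\|_p\le e\sqrt p\,e^{p/(2g)}\Big(\sum_i\mathbb E\zeta_i^2\Big)^{1/2}+2eg\Big(\sum_i\mathbb E|\zeta_i|^p\Big)^{1/p}.\tag{9}$$
To verify it, recall Latała's bound [L97]: if $\sum_i\log\mathbb E|1+\zeta_i/t|^p\le p$, then $\|\sum_i\zeta_i\|_p\le et$. We have
$$\tfrac12\big(|1+u|^p+|1-u|^p\big)\le1+\tfrac12p^2e^{p/g}u^2+(2g|u|)^p,$$
by Taylor's formula when $|u|\le1/g$, and by $1+|u|\le2g|u|$ otherwise. Choose $t$ so that $et$ is the right side of (9). The sum of logarithms is then at most $p/2+1\le p$, which proves (9).

**Upper bound in Theorem 1.** For $w\in E_j$, apply (9) with $\zeta_i=\langle w_i,X_i^j-\widetilde X_i^j\rangle$ and $g=2\gamma$. By Lemma 10, the first term is at most
$$C\sqrt{\beta p}\,e^{-p/(4\gamma)}|w|\le C\beta|w|\le C\beta\|\langle w,\varepsilon^j\rangle\|_p .$$
Consequently,
$$\mathbb E|\langle w,X^j\rangle|^p\le C^p\Big(\mathbb E|\langle w,\widetilde X^j\rangle|^p+\beta^p\,\mathbb E|\langle w,\varepsilon^j\rangle|^p+\beta^p\sum_i\mathbb E|\langle w_i,X_i^j\rangle|^p\Big).$$
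Apply this to each family in turn, conditioning on the others. We obtain
$$\mathbb E|S|^p\le C^p\sum_{I\sqcup J_1\sqcup J_2=[d]}\beta^{p(d-|J_1|)}\sum_{\mathbf i\in[n]^I}
\mathbb E\Big|\Big\langle A\Big[\bigotimes_{j\in I}X_{i_j}^j\Big],\widetilde X^{J_1}\otimes\varepsilon^{J_2}\Big\rangle\Big|^p .$$
Condition on the families in $I$ and apply Proposition 9. Each family in $J_1$ contributes a factor $C\beta$, and each family in $J_2$ a factor $C$. Hence $\mathbb E|S|^p\le C^p\beta^{pd}\Phi_p(A)^p$. ∎

**Upper bound in Theorem 2.** Let $\widetilde S=\langle A,\widetilde X^{[d]}\rangle$. Proposition 9 and Markov's inequality give
$$\mathbb P\big(|\widetilde S|>C\beta^d\|A\|_{(p)}\big)\le e^{-p}.$$
The difference $S-\widetilde S$ is a telescoping sum of $d$ decoupled chaoses. In each of them, one family has covariance at most $3r^2\beta e^{-p/\gamma}$ times the identity, and the others have covariance at most the identity. Thus
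$$\mathbb E|S-\widetilde S|^2\le C\beta e^{-p/\gamma}|A|^2.$$
By Chebyshev's inequality and (1), $\mathbb P(|S-\widetilde S|>C\beta^d\|A\|_{(p)})\le e^{-p/\gamma}$. Add the two estimates. ∎

## 5. Lower bounds

We follow the block-by-block scheme of [AL]. Montgomery-Smith's theorem [MS] gives absolute constants such that, for independent random signs $\eta_i$ and real $t_i$,
$$\mathbb P\Big(\sum_i\eta_it_i\ge c\sum_iu_i|t_i|\Big)\ge e^{-Cp}\qquad\text{if }0\le u_i\le1,\ \sum_iu_i^2\le p,\ p\ge2.\tag{10}$$

**Lemma 11.** Let $b\in E_I$ and $x\in B_I(p)$.

(a) Under (H$_\beta$), $\ \mathbb P\big(|\langle b,X^I\rangle|\ge c_\beta|\langle b,x\rangle|\big)\ge e^{-C_\beta p}$.

(b) Without (H$_\beta$), $\ \|\langle b,X^I\rangle\|_p\ge c|\langle b,x\rangle|$.

*Proof.* **Case 1: $x\in R_{I,s}(p)$.** Put
$$u_i=|x_{s,i}|,\qquad T_i=\langle b_{s,i},X_i^s\otimes X^{I\setminus\{s\}}\rangle,\qquad\Delta=\sum_iu_i|b_{s,i}|\ge|\langle b,x\rangle|.$$
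Then $\langle b,X^I\rangle=\sum_iT_i$, and the law of $(T_i)_i$ is invariant under coordinatewise sign changes.

Under (H$_\beta$), Lemma 5 shows that $T=\sum_iu_i|T_i|$ satisfies $\mathbb ET\ge c_\beta\Delta$ and $\|T\|_2\le\Delta$. By the Paley–Zygmund inequality, $T\ge c_\beta\Delta/2$ with probability at least $c_\beta^2/4$. Applying (10) conditionally on $(|T_i|)_i$ proves (a).

The same argument applies to the sign vectors, with constants depending only on $d$. Hence $\|\langle b,\varepsilon^I\rangle\|_p\ge c|\langle b,x\rangle|$. By conditioning on all families but one, (b) now follows from
$$\|\langle w,X^j\rangle\|_p\ge c\|\langle w,\varepsilon^j\rangle\|_p\qquad(w\in E_j).$$
To prove this, assume the left side is finite, and let $q$ be the largest even integer not exceeding $p$. Expand the $q$th power and use $\mathbb E\langle w_i,X_i^j\rangle^{2k}\ge|w_i|^{2k}$. This gives the first inequality in
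$$\|\langle w,X^j\rangle\|_q\ge\Big\|\sum_i\eta_i|w_i|\Big\|_q\ge\frac1{\sqrt3}\Big\|\sum_i\eta_i|w_i|\Big\|_p\ge\frac1{\sqrt3\,r}\|\langle w,\varepsilon^j\rangle\|_p .$$
The second is hypercontractivity for signs, since $(p-1)/(q-1)\le3$. The third follows from the contraction principle, applied to each of the at most $r$ coordinates of the $w_i$.

**Case 2: $I=\{j\}$.** Write $x=x'+x''$, where $x''$ consists of the rows in $F=\{i:|x_i|>1\}$. Case 1 applies to $x'$. Moreover, $|F|\le p$ and $\sum_{i\in F}N_i^j(x_i)\le p$.

Consider the event that $\langle b_i,X_i^j\rangle\ge|\langle b_i,x_i\rangle|$ for all $i\in F$ and that $\sum_{i\notin F}\langle b_i,X_i^j\rangle\ge0$. By independence and symmetry, its probability is at least $2^{-p-1}e^{-p}$. On this event $\langle b,X^j\rangle\ge|\langle b,x''\rangle|$, so (a) and (b) hold for $x''$.

One of $|\langle b,x'\rangle|$ and $|\langle b,x''\rangle|$ is at least $|\langle b,x\rangle|/2$, which finishes the proof. ∎

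**Lower bound in Theorem 2.** Fix a partition $\{I_1,\dots,I_k\}$ and $x^{I_l}\in B_{I_l}(p)$. For $0\le l\le k$, put
$$S_l=\langle A,X^{I_1}\otimes\dots\otimes X^{I_l}\otimes x^{I_{l+1}}\otimes\dots\otimes x^{I_k}\rangle .$$
Condition on the first $l-1$ blocks. By Lemma 11(a), $|S_l|\ge c_\beta|S_{l-1}|$ with conditional probability at least $e^{-C_\beta p}$. Hence $|S|\ge c_\beta^k|S_0|$ with probability at least $e^{-kC_\beta p}$. Choose the parameters so that $|S_0|\ge\|A\|_{(p)}/2$. ∎

**Lower bound in Theorem 1.** The same iteration with Lemma 11(b) gives
$$\|\langle H,X^J\rangle\|_p\ge c\|H\|_{(p)}\qquad(J\subseteq[d],\ H\in E_J).\tag{11}$$
For independent symmetric real $\zeta_i$ and $p\ge2$,
$$\mathbb E\Big|\sum_i\zeta_i\Big|^p\ge\mathbb E\Big(\sum_i\zeta_i^2\Big)^{p/2}\ge\sum_i\mathbb E|\zeta_i|^p .$$
Apply this conditionally to each family in $I$, and then apply (11) with $J=[d]\setminus I$. We get
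$$\mathbb E|S|^p\ge c^p\sum_{\mathbf i\in[n]^I}\mathbb E\Big\|A\Big[\bigotimes_{j\in I}X_{i_j}^j\Big]\Big\|_{(p)}^p .$$
Summing over the $2^d$ sets $I$ gives the result. ∎

## 6. Optimality and the corollaries

### 6.1 The factor $\beta^d$ is optimal

Hypothesis (H$_\beta$) weakens as $\beta$ grows, so it suffices to consider integers $\beta\ge3$. Put
$$\delta=\beta^{-4\beta},\qquad p=\beta\log\beta,\qquad n=\lfloor1/(p\delta)\rfloor .$$
Let each variable equal $\pm\delta^{-1/2}$ with probability $\delta/2$ each, and $0$ otherwise. Then $\|X\|_{2+1/\beta}=\delta^{-1/(4\beta+2)}\le\beta$, and the kurtosis is $\beta^{4\beta}$. Let all entries of $A$ equal $1$.

For $z\ne0$ we have $N(z)\ge4p$. So every $B_I(p)$ lies in the Euclidean ball of radius $\sqrt p$. A slice of order $k$ therefore has $\|\cdot\|_{(p)}$-norm at most $(pn)^{k/2}\le\delta^{-k/2}$. Also $n\,\mathbb E|X|^p\le\delta^{-p/2}$. Hence $\Phi_p(A)\le2^d\delta^{-d/2}$.

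In one family, the probability that exactly $\beta$ variables are nonzero and all of these are positive is at least
$$\Big(\frac{n\delta}{2\beta}\Big)^\beta(1-n\delta)\ge\tfrac12(4p\beta)^{-\beta}\ge\tfrac12e^{-4p}.$$
Thus
$$\|S\|_p=\Big\|\sum_iX_i^1\Big\|_p^d\ge\big(c\beta\delta^{-1/2}\big)^d\ge c'\beta^d\,\Phi_p(A).$$
This completes the proof of Theorem 1. ∎

### 6.2 Proof of Corollary 3

The variables in [M26, Theorem 1.2] are normalized as $X_i^j/e$. The corresponding block sets are
$$\mathcal B_{I,s}=\Big\{x\in E_I:\sum_iM_i^s(|x_{s,i}|)\le p\Big\},\qquad
M_i^s(t)=\begin{cases}t^2,&t\le1,\\N_i^s(et),&t>1.\end{cases}$$
The Adamczak–Latała expression $\|A\|_p^{\mathrm{AL}}$ is the sum, over all partitions and all choices $s_I\in I$, of the suprema of $\langle A,\bigotimes_Ix^I\rangle$ over $x^I\in\mathcal B_{I,s_I}$.

Since $B_I(p)/e\subseteq\bigcup_s\mathcal B_{I,s}$, we have $\|A\|_{(p)}\le e^d\|A\|_p^{\mathrm{AL}}$.

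Conversely, let $x\in\mathcal B_{I,s}$. Its rows of length at most one form an element of $R_{I,s}(p)$. For the other rows put $y_i=e|x_{s,i}|$. Lemma 6 gives $N_i^s(y_i)\ge2$, so $\sum\kappa_i^s(y_i)\le p$ over these rows. Inequality (4), which now holds in every order, yields
$$|\langle b,x\rangle|\le C\|b\|_{(p)}\qquad\text{for all }b\in E_I.$$
With the other blocks fixed, we may therefore replace $x$ by a product of admissible tensors over a partition of $I$, losing a constant factor. Doing so for each block gives $\|A\|_p^{\mathrm{AL}}\le C\|A\|_{(p)}$.

Now assume (R), and let the constants depend on $d$ and $K$. Then (H$_\beta$) holds with $\beta=K$, and $\|X_i^j\|_p\le p^{\log_2K}$. We claim that
$$\widehat N_i^j\big(\|X_i^j\|_p/C\big)\le p.\tag{12}$$
Let $q=p/\log(4K^2)$. If $q<1$, then $\|X_i^j\|_p\le C$, and (12) is clear. Otherwise, the Paley–Zygmund inequality gives
$$\mathbb P\big(|X_i^j|\ge\|X_i^j\|_q/2\big)\ge(4K^2)^{-q}=e^{-p},$$
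and (R) gives $\|X_i^j\|_p\le C\|X_i^j\|_q$. This proves (12).

Fix $I$ and put $\alpha_{\mathbf i}=\|A_{\mathbf i}\|_{(p)}\prod_{j\in I}\|X^j_{i_j}\|_p$. By (12) and (1), $\max_{\mathbf i}\alpha_{\mathbf i}\le C\|A\|_{(p)}$.

An element of $B_{\{j\}}(p)$ has at most $p$ coordinates of modulus greater than $1$. By Markov's inequality, each has modulus at most $e\|X_i^j\|_p$. So all block sets have Euclidean radius at most $Cp^C$, and $\sum_{\mathbf i}\alpha_{\mathbf i}^2\le Cp^C|A|^2$. Interpolating as in [KL, Remark 3],
$$\sum_{\mathbf i}\alpha_{\mathbf i}^p\le\big(C\|A\|_{(p)}\big)^{p-2}\,Cp^C|A|^2\le\big(C'\|A\|_{(p)}\big)^p .$$
Sum over $I$. ∎

### 6.3 Proof of Corollary 4

Let $f_k=\langle A_k,P^{\otimes k}\rangle$. For $t\in[0,1]$, resample each $Z_i$ independently with probability $1-t$ and take the conditional expectation given $Z$. This operation is a contraction on $L_p$, and it maps $\sum_kf_k$ to $\sum_kt^kf_k$. Taking $t=1/D,2/D,\dots,1$ and inverting the Vandermonde matrix gives
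$$\|f(Z)-\mathbb Ef(Z)\|_p\asymp_D\sum_{k=1}^D\|f_k\|_p .$$

The decoupling theorem of de la Peña and Montgomery-Smith [dM] concerns sums $\sum h_{i_1\dots i_k}(Z_{i_1},\dots,Z_{i_k})$ over distinct indices. If the kernels are invariant under simultaneous permutations of indices and arguments, it compares the tails of this sum, in both directions, with those of the version that uses an independent copy of $Z$ in each argument. The constants depend only on $k$. Hence
$$\|f_k\|_p\asymp_k\|\langle A_k,P^1\otimes\dots\otimes P^k\rangle\|_p,$$
where the $P^j$ are independent copies of $P$.

The vectors $P_i^j$ are independent and centered. Multiplying them by independent signs changes the last norm by a factor of at most $2^k$ in either direction. The resulting vectors are symmetric, isotropic, of dimension at most $D$, and satisfy (H$_\beta$). Theorem 1 gives the stated inequalities.

The last assertion follows from the equivalence of norms on the finite-dimensional space $\mathcal V_1$. ∎
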